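# Rapid Mixing of the Kawasaki Dynamics on Random Regular Graphs up to the Asymptotic Reconstruction Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bauerschmidt, Bodineau, and Dagallier conjectured that the Kawasaki dynamics for the fixed-magnetization Ising model on a random $\Delta$-regular graph mix rapidly up to the reconstruction threshold $\beta_r(\Delta)$. We prove this asymptotically in the degree. For large $\Delta$ and $\beta\le(1-\varepsilon)\beta_r$, the spectral gap is $\Omega(1/n)$ at every magnetization, so the chain mixes in $O(n^2)$ steps from every initial state. This bound on the gap fails at $\beta_r$. We obtain the same range for the antiferromagnetic Glauber dynamics. The proof rests on a criterion, valid at every degree and every $|\beta|<\beta_r$, that deduces a spectral gap from the absence of non-constant fixed points of belief propagation.

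## 1. Introduction

Let $G=(V,E)$ be a graph on $n$ vertices. We identify $\sigma\in\{\pm1\}^V$ with its set of $+1$ vertices and write $m_G(\sigma)$ for its number of monochromatic edges. The *Ising model* is the distribution
$$\mu_{G,\beta,\lambda}(\sigma)\propto\lambda^{|\sigma|}e^{\beta m_G(\sigma)}.$$
Conditioning on $|\sigma|=k$ gives the *fixed-magnetization model* $\hat\mu_{G,\beta,k}$. Its natural Markov chain is the (global) *Kawasaki dynamics* $\mathcal K_{\beta,k}$, which proposes to exchange a uniformly random $+1$ spin with a uniformly random $-1$ spin and accepts by the Metropolis rule.

In the worst case over graphs of maximum degree $\Delta$, the model is governed by the uniqueness threshold $\beta_u=\log\frac{\Delta}{\Delta-2}$. Carlson, Davies, Kolla, and Perkins [7] showed that sampling at small magnetization is hard above $\beta_u$. Kuchukova, Pappik, Perkins, and Yap [14] proved that the Kawasaki dynamics mix in $O(n^2)$ steps below $\beta_u$, and can need exponential time above it.

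The slowly mixing graphs in [14] are unions of several random regular graphs, and the bottleneck comes from dividing the $+1$ spins unevenly among the components. A single random regular graph has no such bottleneck. There the relevant value should be the *reconstruction threshold* $\beta_r(\Delta)$, defined by $\rho=1$, where
$$\theta=\tanh(\beta/2),\qquad \rho=|\theta|\sqrt{\Delta-1}.$$
The two thresholds have different orders: $\beta_u\sim2/\Delta$ and $\beta_r\sim2/\sqrt\Delta$.

Bauerschmidt, Bodineau, and Dagallier [2] conjectured rapid mixing for all $\beta<\beta_r$, and proved it up to about $\beta_r/8$. Gheissari, Perkins, and Yap [12] determined the free energy and local limit of $\hat\mu_{G,\beta,k}$ below $\beta_r$. Recent results on phase ordering [15, 19] concern the Glauber dynamics from biased initial states. Our main result determines the threshold for optimal relaxation of the Kawasaki dynamics up to a factor $1+o_\Delta(1)$.

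**Theorem 1.1.** *Let $G$ be a uniformly random $\Delta$-regular graph on $n$ vertices.*

1. *For every $\varepsilon>0$ there is $\Delta_0$ with the following property. If $\Delta\ge\Delta_0$ and $0\le\beta\le(1-\varepsilon)\beta_r$, there is $c>0$ such that, with high probability, $\mathrm{gap}(\mathcal K_{\beta,k})\ge c/n$ for all $1\le k\le n-1$. In particular, the mixing time is $O(n^2)$.*
2. *If $\Delta\ge3$ and $\beta\ge\beta_r$, then $n\cdot\mathrm{gap}(\mathcal K_{\beta,n/2})\to0$ in probability along even $n$.*

The proof also covers the antiferromagnet. For this model on random regular graphs, zeros and algorithms up to $\beta_r$ are studied in [3], while the mixing results [1, 8] stop a constant factor short of $\beta_r$. For recent progress on the dense analogue, the Sherrington–Kirkpatrick model, see [18].

**Theorem 1.2.** *For $\Delta\ge\Delta_0(\varepsilon)$, $-(1-\varepsilon)\beta_r\le\beta\le0$ and $\lambda>0$, with high probability the Glauber dynamics for $\mu_{G,\beta,\lambda}$ have spectral gap $\Omega(1/n)$ and mixing time $O(n^2)$.*

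Both theorems come from a criterion involving *belief propagation*. For a field $\kappa$, this is the map on messages $\psi_{u\to v}\in[-|\beta|/2,|\beta|/2]$ given by
$$(\mathrm{BP}_\kappa\psi)_{u\to v}=g\Big(\kappa+\sum_{w\sim u,\,w\ne v}\psi_{w\to u}\Big),\qquad g(x)=\operatorname{artanh}(\theta\tanh x).$$
Write $\|\cdot\|$ for the root mean square. Call a sequence $(G_n)$ *homogeneous at $\beta$* if for all $K,\gamma>0$ there is $\delta>0$ such that the following holds for large $n$: whenever $|\kappa|\le K$ and $\|\psi-\mathrm{BP}_\kappa\psi\|\le\delta$, the vector $\psi$ is within $\gamma$ of a constant vector. A sequence is *typical* if it has three standard properties of random regular graphs, listed in Section 2.2.

**Theorem 1.3.** *Let $\Delta\ge3$ and $|\beta|<\beta_r$, and let $(G_n)$ be typical and homogeneous at $\beta$. If $\beta\ge0$, then $\mathrm{gap}(\mathcal K_{\beta,k})=\Omega(1/n)$ uniformly in $k$. If $\beta\le0$, then the Glauber dynamics have gap $\Omega(1/n)$ for every $\lambda>0$.*

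We do not prove the conjecture of [2] for small $\Delta$, or for $\beta$ within a factor $1-o_\Delta(1)$ of $\beta_r$. By Theorem 1.3, these cases would follow from a positive answer to a static question.

**Question 1.4.** Are random $\Delta$-regular graphs homogeneous at every $|\beta|<\beta_r$, for every $\Delta\ge3$?

### 1.1 Overview of Techniques

**Rapid mixing.** Suppose the gap degenerates. We view the gradient of a slow eigenfunction from a random vertex and pass to a limit on the infinite tree. The Bochner identity of Boudou, Caputo, Dai Pra, and Posta [5] shows that a certain quadratic form is non-positive on this limit.

We split that form using an orthogonal decomposition indexed by subtrees. The nonlinear components are non-negative. The linear component is the Bethe Hessian [21] at a fixed point of belief propagation. At a constant fixed point, Friedman's theorem leaves this Hessian with at most one negative direction, and the conservation law removes it. Hence every component vanishes, and a mass transport argument shows that the gradient is zero. This last step is in the spirit of Varadhan's theorem on closed forms [20].

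**Absence of metastable states.** For large $\Delta$, a fixed point approximately solves a TAP equation. We exclude solutions of large variance by a first-moment computation modelled on those of Bray and Moore [6] and of Fan, Mei, and Montanari [9]. A solution of small variance is generated by a sparse vector. This vector would predict randomly deleted edges better than its entropy permits.

### 1.2 Outline

Section 2 collects preliminaries, and Section 3 proves Theorem 1.3. Section 4 proves homogeneity, which gives Theorem 1.1(1) and Theorem 1.2. Section 5 proves Theorem 1.1(2).

## 2. Preliminaries

Norms and inner products are those of $L^2$ for the probability measure at hand. For vectors indexed by vertices or directed edges the measure is uniform, and $\bar x$ denotes the mean. We write $\nabla_vf(\sigma)=f(\sigma\cup\{v\})-f(\sigma\setminus\{v\})$, and $T$ is the infinite $\Delta$-regular tree with root $o$. In Sections 2 and 3 we assume $\rho<1$, and constants may depend on $\Delta$, $\beta$, and a bound on the fields.

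### 2.1 Spectral Gaps

A reversible chain with stationary law $\pi$ has mixing time $O(\mathrm{gap}^{-1}\log(1/\min\pi))$ after the usual lazy modification. For our chains the logarithm is $O(n)$. The Dirichlet form of $\mathcal K_{\beta,k}$ is within constant factors of
$$\mathcal E_{\mathcal K}(f)=\frac1{k(n-k)}\,\mathbb E\sum_{u\in\sigma,\ v\notin\sigma}\big(f(\sigma-u+v)-f(\sigma)\big)^2.$$

**Lemma 2.1** ([14, Section 3.4]). *For $\beta\ge0$ there is $\alpha>0$ such that $\mathrm{gap}(\mathcal K_{\beta,k})=\Omega(1/n)$ whenever $1\le\min(k,n-k)\le\alpha n$.*

### 2.2 Random Regular Graphs

A sequence of $\Delta$-regular graphs, with adjacency matrices $A$, is *typical* if the following hold.

- **(G1)** On $\mathbf 1^\perp$, the norm of $A$ is at most $2\sqrt{\Delta-1}+o(1)$.
- **(G2)** For each $\ell$ and all large $n$, every ball of radius $\ell$ contains at most one cycle.
- **(G3)** For each $\epsilon>0$ there is $\epsilon'>0$ such that, for large $n$, every set $U$ with $|U|\le\epsilon'n$ spans at most $(1+\epsilon)|U|$ edges.

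Each property holds with high probability for random regular graphs [10, 13, 22]. By a diagonal argument, there are sets of graphs of probability $1-o(1)$ from which every sequence is typical. By (G2), balls of any fixed radius are trees around all but $o(n)$ vertices.

We compute probabilities in the configuration model, which suffices by [22]. Consider a uniform perfect matching of $2m$ points, divided into a bounded number of classes with frequencies $\pi$. Let $P$ be the empirical law of the pair of classes along a directed edge. Stirling's formula gives
$$\mathbb P(P=P_0)\le\exp\big(-mD(P_0\,\|\,\pi\otimes\pi)+o(m)\big).\tag{2.1}$$
We use this together with the inequality $D(P\|Q)\ge\mathbb E_P\phi-\log\mathbb E_Qe^\phi$.

### 2.3 The Bethe Hessian

Messages $\psi$ and a field $\kappa$ determine a law on each edge $uv$. It is proportional to $\exp(\frac\beta2\sigma_u\sigma_v+\kappa_u\sigma_u+\kappa_v\sigma_v)$, where $\kappa_u=\kappa+\sum_{w\ne v}\psi_{w\to u}$ and $\kappa_v$ is defined symmetrically. Its correlation coefficient $r_{uv}$ has the sign of $\theta$, and $r_{uv}^2=g'(\kappa_u)g'(\kappa_v)\le\theta^2$. The *Bethe Hessian* $H$ is defined by
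$$x^{\mathsf T}Hx=\sum_vx_v^2+\sum_{uv\in E}\frac{r_{uv}^2(x_u^2+x_v^2)-2r_{uv}x_ux_v}{1-r_{uv}^2}.\tag{2.2}$$

**Lemma 2.2.** *Let $(G_n)$ be typical. There are $c,C,\gamma>0$ such that, for large $n$ and every $\psi$ within $\gamma$ of a constant,*
$$\langle x,Hx\rangle\ge c\|x\|^2-C\,\mathbf 1_{\beta>0}\,\bar x^2\qquad\text{for all }x\in\mathbb R^V.$$

*Proof.* We may assume $\rho>0$. There is $r$ between $0$ and $\theta$ such that $|r_{uv}-r|\le\gamma'$ except on $\gamma'n$ *bad* edges, where $\gamma'\to0$ as $\gamma\to0$.

Fix a large $\ell$. Take $O(1/\ell)$-Lipschitz functions with $\chi_1^2+\chi_2^2=1$, such that $\chi_1$ vanishes at the ends of bad edges and $\chi_2$ vanishes at distance more than $\ell$ from them. Then
$$\langle x,Hx\rangle=\sum_{i=1,2}\langle\chi_ix,H\chi_ix\rangle+O(\ell^{-2})\|x\|^2.$$

On $\chi_1x$, the matrix $H$ agrees up to $O(\gamma')$ with $(1+(\Delta-1)r^2-rA)/(1-r^2)$. By (G1), this matrix is at least $(1-\rho)^2-o(1)$ on $\mathbf 1^\perp$. Its eigenvalue on $\mathbf 1$ is bounded, and is at least $1$ if $r\le0$.

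For small $\gamma$, property (G3) applies to every subset of the support of $\chi_2$. By max-flow min-cut, the edges inside this support have a fractional orientation with out-degrees at most $1+\epsilon$. Edges leaving the support contribute non-negatively to (2.2). For an edge oriented from $u$ to $v$, the summand is
$$\frac{(x_u-r_{uv}x_v)^2}{1-r_{uv}^2}-x_u^2\ \ge\ -\rho x_u^2-\frac{\rho(1-\rho)}{\Delta-1}x_v^2.$$
Summing gives $\langle\chi_2x,H\chi_2x\rangle\ge((1-\rho)^2-\epsilon)\|\chi_2x\|^2$. Finally, Cauchy–Schwarz gives $\overline{\chi_1x}=\bar x+o_\gamma(1)\|x\|$. ∎

### 2.4 The Ising Model on Finite Trees

Consider the Ising model with bounded fields on a finite rooted tree of maximum degree $\Delta$. Let $E_U$ average over the spins in $U$ given all other spins. Let $T_v$ consist of $v$ and its descendants, and define the orthogonal projection $Y_v=E_{T_v\setminus v}-E_{T_v}$. The next lemma contains the Poincaré inequality of Berger, Kenyon, Mossel, and Peres [4]. The recursion in its proof follows Martinelli, Sinclair, and Weitz [17].

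**Lemma 2.3.** *For every function $X$,*
$$\operatorname{Var}X\le\sum_v\|Y_vX\|^2\le C\sum_v\|\nabla_vX\|^2.$$

*Proof.* Reveal the spins in breadth-first order. The martingale increment at $v$ is a conditional expectation of $Y_vX$. This gives the first inequality. It also shows that, if $U$ consists of the top few levels, then $\operatorname{Var}\mathbb E[X\mid\sigma_U]\le\sum_{v\in U}\|Y_vX\|^2$.

Fix $v$ and condition on the spins outside $T_v$. Let $\hat\sigma$ be $\sigma_v$ standardized, so that $\|Y_vX\|^2=\operatorname{Cov}(\hat\sigma,X)^2$. Let $U$ and $U^+$ be the vertices of $T_v$ at depth less than $\ell$ and at most $\ell$, respectively.

The function $\phi=E_U\hat\sigma$ depends only on the spins at depth $\ell$. Each of them changes it by $O(|\theta|^\ell)$, because $|g'|\le|\theta|$. In the top-down coupling, a disagreement crosses an edge with probability at most $|\theta|$. So the martingale increment of $\phi$ at a vertex of depth $j$ is $O(|\theta|^j\rho^{2(\ell-j)})$. Summing the squares gives $\operatorname{Var}\phi=O(\rho^{2\ell})$.

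Writing $\hat\sigma=(\hat\sigma-\phi)+\phi$ and applying Cauchy–Schwarz to each term,
$$\|Y_vX\|^2\le C_\ell\sum_{j\in U}\|\nabla_jX\|^2+C\rho^{2\ell}\sum_{j\in U^+}\|Y_jX\|^2.$$
Remove the conditioning and sum over $v$. Each $j$ occurs at most $\ell+1$ times, so for large $\ell$ the last term can be absorbed on the left. ∎

Let $\Pi_{\rm lin}$ be the projection onto affine functions of the spins. For a subtree $S$ with at least two vertices, let $\Pi_S$ be the projection onto those functions of $\sigma_S$ that are orthogonal to all functions of $\sigma_{S-v}$, for every leaf $v$ of $S$.

**Lemma 2.4.** *The following hold.*

1. *$\Pi_S$ annihilates functions of $\sigma_{S'}$ for every subtree $S'\not\supseteq S$. Moreover, $I=\Pi_{\rm lin}+\sum_S\Pi_S$ is an orthogonal decomposition.*
2. *If $S$ contains the root and $v$ is a non-root leaf of $S$, then $\Pi_S\le Y_v$.*
3. *The inverse of the correlation matrix of the spins is (2.2), with $r_{uv}$ the true edge correlations.*

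*Proof.* By the Markov property, conditioning a function of $\sigma_{S'}$ on $\sigma_S$ gives a function of $\sigma_{S\cap S'}$, or of a single spin if $S\cap S'=\emptyset$. In either case some leaf of $S$ is missed. This gives orthogonality. Induction on $|S|$ shows that the spaces span.

A function in the range of $\Pi_S$ is fixed by $E_{T_v\setminus v}$ and annihilated by $E_{T_v}$, which gives (2). Correlations multiply along paths, and (3) follows by direct multiplication. ∎

## 3. Rapid Mixing

### 3.1 Softening the Constraint

We study measures $\mu(\sigma)\propto\exp(\beta m_G(\sigma)-\Phi(|\sigma|))$ in two cases.

- **(a)** $\beta\le0$ and $\Phi(N)=-N\log\lambda$.
- **(b)** $\beta\ge0$ and $\alpha n\le k\le(1-\alpha)n$, with $\Phi(k+j)=j^2/(2W)$ for $|j|\le KW$ and $\Phi(k+j)=K|j|-K^2W/2$ otherwise.

Here $K$ is a large constant. In particular, we require $\tanh(K/2-\beta\Delta/2)>1-2\alpha$. Put
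$$w_v=\mathbf 1_{v\notin\sigma}\frac{\mu(\sigma+v)}{\mu(\sigma)},\qquad L_vf=(\mathbf 1_{v\in\sigma}-w_v)\nabla_vf,\qquad L=\sum_vL_v.$$
Each $L_v$ is self-adjoint, $E_vL_v=0$, and $\langle f,L_vf\rangle=\mathbb E\,w_v(\nabla_vf)^2\asymp\|\nabla_vf\|^2$.

**Proposition 3.1.** *Assume the hypotheses of Theorem 1.3. In case (b), assume also that $W\to\infty$ and $W=o(n)$. Then $\mathrm{gap}(L)$ is bounded away from zero.*

*Proof of Theorem 1.3.* Case (a) gives the claim for the Glauber dynamics. For the Kawasaki dynamics, Lemma 2.1 reduces us to $k$ as in (b). It suffices to show that
$$\mathrm{gap}(L)\le C(W)\,n\cdot\mathrm{gap}(\mathcal K_{\beta,k}).\tag{3.1}$$
Indeed, if $n\cdot\mathrm{gap}(\mathcal K_{\beta,k})\to0$ along a subsequence, then letting $W\to\infty$ slowly contradicts Proposition 3.1.

Extend a function $f$ on $k$-sets by $\tilde f(\sigma)=\mathbb Ef(\tau)$, where $\tau$ is a uniform subset or superset of $\sigma$ of size $k$. If $|\sigma|=k+j$ with $j\ge0$ and $v\notin\sigma$, then
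$$\nabla_v\tilde f(\sigma)=\tfrac{k}{k+j+1}\,\mathbb E\big[f(\tau-u+v)-f(\tau)\big],$$
where $u$ is uniform in $\tau$. The total mass that level $k+j$ sends to a given $\tau$ is at most
$$\mu(\tau)\,e^{\beta\Delta j-\Phi(k+j)}\tbinom{n-k}{j}\big/\tbinom{k+j}{j}\le\mu(\tau)\,(e^{\beta\Delta}/\alpha)^je^{-\Phi(k+j)}.$$
This is summable in $j$ for large $K$. The lower levels are symmetric. By Jensen's inequality, $\langle\tilde f,L\tilde f\rangle\le C(W)\,\mu(|\sigma|=k)\,n\,\mathcal E_{\mathcal K}(f)$. Since $\operatorname{Var}_\mu\tilde f\ge\mu(|\sigma|=k)\operatorname{Var}_{\hat\mu}f$, we obtain (3.1). ∎

The rest of this section proves Proposition 3.1. Suppose that $\mathrm{gap}(L)\to0$ along a subsequence. Let $f$ be a corresponding eigenfunction with $\langle f,Lf\rangle=1$, so that $\|Lf\|^2\to0$.

### 3.2 The Bochner Identity

For $u\ne v$ let $w_{uv}=\mathbf 1_{u,v\notin\sigma}\,\mu(\sigma+u+v)/\mu(\sigma)$. Summing over the four values of $(\sigma_u,\sigma_v)$ gives the identity of [5],
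$$\langle L_uf,L_vf\rangle=\mathbb E\big[w_{uv}(\nabla_u\nabla_vf)^2+(w_uw_v-w_{uv})\nabla_uf\,\nabla_vf\big].$$
If $u\not\sim v$, then $w_{uv}=w_uw_ve^{-\Phi''}$. Here $\Phi''$ is the second forward difference of $\Phi$ at $|\sigma|$, which is non-negative and uniformly $o(1)$. Summing over all pairs,
$$\sum_{d(u,v)\le1}\langle L_uf,L_vf\rangle+\sum_{d(u,v)\ge2}\mathbb E\,w_{uv}(\nabla_u\nabla_vf)^2+\mathbb E\,(1-e^{-\Phi''})\Big(\sum_vw_v\nabla_vf\Big)^2=o(1).\tag{3.2}$$
The first term is $O(1)$. The other two are non-negative, so they are also $O(1)$.

We next isolate the short cycles. Let $D_\ell$ be the set of vertices within distance $\ell$ of a cycle of length at most $\ell$, and put $\mathcal E(U)=\sum_{v\in U}\langle f,L_vf\rangle$. Along a further subsequence, each $\mathcal E(D_\ell)$ converges, and the limits increase to some $e\le1$.

Choose $\ell_n\to\infty$ so slowly that $\mathcal E(D_{\ell_n})$ and $\mathcal E(D_{3\ell_n})$ both tend to $e$, and set $D=D_{2\ell_n}$. The vertices within any fixed distance of the boundary of $D$ then carry energy $o(1)$. By (G2), we may also assume that $|D|=o(n)$ and that the components of $D$ are unicyclic. Their sizes can be taken to grow so slowly that $\Phi$ is affine, up to $o(1)$, as the spins of one component vary.

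After deleting one edge, Lemma 2.3 gives a uniform spectral gap for $\sum_{v\in U}L_v$ on each component $U$, under every boundary condition. So the pairs inside $U$ contribute at least $c\,\mathcal E(U)$ to the first two sums in (3.2).

### 3.3 Passing to the Tree

Let $\omega:T\to G$ be a uniformly random covering map, independent of $\sigma$. Set $\kappa(\sigma)=-\frac12(\Phi(|\sigma|+1)-\Phi(|\sigma|))$. Take the ultraproduct of the spaces $L^2(\omega,\sigma)$ along our subsequence. Its vectors are bounded sequences, and its inner product is the limit of the inner products along a fixed ultrafilter. Limits in $n$ below are taken along this ultrafilter.

Put $\chi=\sqrt n\,\mathbf 1_{\omega(o)\notin D}$. For $i\in T$ and a finite subtree $B\subset T$, define
$$a_i=(\chi\nabla_{\omega(i)}f),\qquad h_i=(\chi L_{\omega(i)}f),\qquad F_B=\big(\chi(f-E_{\omega(B)}f)\big).$$
A *local operator* is a finite sum of products of spin flips at vertices $\omega(i)$ and continuous functions of $\kappa$ and finitely many spins $\sigma_i=\sigma_{\omega(i)}$. Let $\mathcal H$ be the closed span of all local operators applied to the $a_i$. It contains $h_i$ and $F_B$, and $\nabla_iF_B=a_i$ for $i\in B$.

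Because the boundary of $D$ carries no energy in the limit, $\operatorname{Aut}(T)$ acts unitarily on $\mathcal H$ and permutes these vectors. Because $\Phi''\to0$, the field $\kappa$ commutes with flips on $\mathcal H$, and $E_B$ acts as the Ising conditional expectation with field $\kappa$. Thus Lemmas 2.3 and 2.4 apply in $\mathcal H$ on every finite $B$.

For $d(o,j)\ge2$ we have $\langle h_o,h_j\rangle\asymp\|\nabla_ja_o\|^2$. Let $Q=\sum_{j\in T}\langle h_o,h_j\rangle$. By (3.2) and the bound on the components of $D$, we have $Q+ce\le0$. If $a_o=0$, then $Q=0$ and $e=1$, which is impossible. Therefore
$$a_o\ne0,\qquad Q\le0,\qquad\sum_j\|\nabla_ja_o\|^2<\infty.\tag{3.3}$$

We now let $B\uparrow T$. For infinite $U$, let $E_U$ be the strong limit of the decreasing projections $E_{U\cap B}$. Lemma 2.3 and tensorization give $\|X-E_UX\|^2\le C\sum_{j\in U}\|\nabla_jX\|^2$. By (3.3), $E_{T\setminus B}\to I$ strongly on $\mathcal H$. Hence the vectors $\phi\xi$, with $\phi$ a function of finitely many spins and $E_T\xi=\xi$, span a dense subspace.

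For such $\xi$ we have $(E_B\phi)\xi=E_B(\phi\xi)$, which converges. So conditional probabilities of local events given the spins outside $B$ converge strongly as multiplication operators. Let $\Pi_S^B$ and $\Pi^B_{\rm lin}$ be the projections of Lemma 2.4 in $B$. The operator $\Pi^B_S$ is $E_{B\setminus S}$ followed by a matrix that depends continuously on these probabilities. It therefore converges strongly to a projection $\Pi_S$. Each $\phi\xi$ has only finitely many nonzero components, so $\Pi^B_{\rm lin}$ converges too, and
$$I=\Pi_{\rm lin}+\sum_S\Pi_S\quad\text{on }\mathcal H.$$

### 3.4 The Linear Part

Since $E_ih_i=0$, we have $\Pi_Sh_i=0$ unless $i\in S$, and $h_i$ is uncorrelated with every spin other than $\sigma_i$. Put
$$u_i=E_T(\sigma_ih_i)=2E_T(w_ia_i).$$
Let $x_i$ be $u_i$ divided by the limiting conditional standard deviation of $\sigma_i$. Lemma 2.4(3) gives $\langle\Pi_{\rm lin}h_i,\Pi_{\rm lin}h_j\rangle=\langle x_i,H_{ij}x_j\rangle$, where $H$ is formed from the limiting edge correlations.

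**Lemma 3.2.** *We have $\sum_j\langle x_o,H_{oj}x_j\rangle\ge c\|u_o\|^2$.*

*Proof.* Every $X\in\mathcal H$ has the following property:

> $(*)$ Flipping the spin at an independent uniform vertex changes $X$ by $o(1)$ in $L^2$.

For $a_i$ this follows from (3.2), and it is preserved by local operators and by limits.

Let $\omega'$ be an independent covering, and let $\phi$ be a continuous local function of $(\sigma\circ\omega',\kappa)$. By $(*)$, $\mathbb E[X^2(\phi-E_{\omega'(B)}\phi)]\to0$. So, under the weight $X^2$, the law of $(\sigma\circ\omega',\kappa)$ converges to a mixture of Gibbs measures on $T$ with field $\kappa$. We use this twice.

*Step 1: approximate fixed points.* Let $\psi^R(\sigma)$ be the $R$-th iterate of $\mathrm{BP}_{\kappa(\sigma)}$ started from $\psi_{u\to v}=\beta\sigma_u/2$. On a tree, $\psi^R_{u\to v}$ is a continuous function of the law of $(\sigma_u,\sigma_v)$ given the spins at distance at least $R$. By backward martingale convergence, it converges under every Gibbs measure. Hence, for all $X\in\mathcal H$ and $\delta>0$,
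$$\lim_{R\to\infty}\lim_n\mathbb E\big[X^2;\ \|\psi^{R+1}-\psi^R\|>\delta\big]=0.\tag{3.4}$$

*Step 2: the conservation law.* Consider case (b). If $\Phi''\ne1/W$, then either $\kappa=K/2-o(1)$ and $|\sigma|\le k$, or $\kappa=-K/2+o(1)$ and $|\sigma|\ge k$. A Gibbs measure with field $K/2$ has mean spin greater than $1-2\alpha$, and symmetrically for $-K/2$. So this event has weight $o(1)$ under $a_o^2$.

On the complement, (3.2) shows that $\sum_vw_v\nabla_vf$ has second moment $O(W)=o(n)$. Since $|D|=o(n)$, it follows that $\mathbb E_\omega[w_oa_o]\to0$ in $L^2$. The function $Z=\mathbb E_\omega[E_B(w_oa_o)]$ satisfies $(*)$, and therefore
$$\|Z\|^2=\langle E_BZ,w_oa_o\rangle=\langle Z,w_oa_o\rangle+o(1)=o(1).\tag{3.5}$$

*Step 3: conclusion.* Approximate $u_i$ by $2E_B(w_ia_i)$, where $B$ is the ball of radius $R$ around $i$. Compute the standard deviations and $H$ from $\psi^R$. This yields vectors $u^R(\sigma),x^R(\sigma)\in\mathbb R^V$ and a Bethe Hessian $H^R(\sigma)$ on $G$, with
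$$\sum_j\langle x_o,H_{oj}x_j\rangle=\lim_R\lim_n\mathbb E\langle x^R,H^Rx^R\rangle.$$
By (3.4) with $X=x_o$, and by homogeneity, we may restrict to those $\sigma$ for which $\psi^R$ is within an arbitrarily small $\gamma$ of a constant. Now apply Lemma 2.2. The standard deviations are also nearly constant, so
$$(\overline{x^R})^2\le C(\overline{u^R})^2+C\gamma^2\|x^R\|^2.$$
In case (b), the first term on the right vanishes in the limit by (3.5). ∎

### 3.5 The Nonlinear Part

We use the mass transport principle in the following form. If $\phi(S,i)$ is $\operatorname{Aut}(T)$-invariant and $\sum_{S\ni o}|\phi(S,o)|<\infty$, then
$$\sum_{S\ni o}\phi(S,o)=\sum_{S\ni o}\frac1{|S|}\sum_{i\in S}\phi(S,i).\tag{3.6}$$

**Lemma 3.3.** *We have $u_o=0$ and $\sum_{i\in S}\Pi_Sh_i=0$ for every $S$. Moreover, $\sum_jd(o,j)\|\nabla_ja_o\|^2<\infty$.*

*Proof.* For $0<z<1$ let $Q_z=\sum_jz^{d(o,j)}\langle h_o,h_j\rangle$. If $S\ni o$ has $\ell(S)$ leaves other than $o$, then $\sum_{j\in S}z^{d(o,j)}\le\ell(S)/(1-z)$. By Lemma 2.4(2), Lemma 2.3, and (3.3),
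$$\sum_{S\ni o}\ell(S)\|\Pi_Sh_o\|^2\le\sum_v\|Y_vh_o\|^2<\infty.$$
Using $2|\langle X,X'\rangle|\le\|X\|^2+\|X'\|^2$ and an automorphism exchanging $o$ and $j$, we see that the expansion of $Q_z$ over $j$ and $S$ converges absolutely. So (3.6) gives
$$Q_z=\sum_{d(o,j)\le1}z^{d(o,j)}\langle x_o,H_{oj}x_j\rangle+\sum_{S\ni o}\frac1{|S|}\sum_{i,j\in S}z^{d(i,j)}\langle\Pi_Sh_i,\Pi_Sh_j\rangle.$$
The kernel $z^{d(i,j)}$ is positive definite on a tree, since it is the correlation function of a symmetric two-state Markov chain. Thus every $S$ contributes non-negatively. Letting $z\uparrow1$ and using Fatou's lemma and Lemma 3.2,
$$0\ge Q\ge c\|u_o\|^2+\sum_{S\ni o}\frac1{|S|}\Big\|\sum_{i\in S}\Pi_Sh_i\Big\|^2.$$
This proves the first two claims. The same formula gives $Q_z\ge-C(1-z)$, so $(Q-Q_z)/(1-z)\le C$. The last claim follows by monotone convergence. ∎

*Proof of Proposition 3.1.* Fix an edge of $T$, with sides $T'$ and $T''$. Let $E'$ denote conditional expectation in the model with this edge deleted. These operators are orthogonal projections for an equivalent inner product on $\mathcal H$. Put
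$$Z^B=(I-E'_{B\cap T'})(I-E'_{B\cap T''})F_B.$$
The $Z^B$ form a martingale in $B$. Applying the Poincaré inequality on each side,
$$\|Z^B\|^2\le C\sum_{i\in T',\,j\in T''}\|\nabla_ja_i\|^2=\frac C\Delta\sum_jd(o,j)\|\nabla_ja_o\|^2<\infty.$$
So $Z^B$ converges, and the limit does not depend on the exhaustion.

Within $B$, the difference $F_B-Z^B$ is a sum of functions that each depend on one side only. By Lemma 2.4(1), $\Pi^B_SF_B=\Pi^B_SZ^B$ whenever $S$ contains the edge. Hence $F_S=\lim_B\Pi_S^BF_B$ exists for every $S$, and the family $(F_S)$ is equivariant. Summing over the edges at $o$ gives $\sum_{S\ni o}\|\Pi^B_SF_B\|^2\le C$.

Let $c^B$ be the coefficient of $\sigma_o$ in $\Pi^B_{\rm lin}F_B$. It is bounded in $\mathcal H$, because $2c^B=a_o-\nabla_o\sum_{S\ni o}\Pi_S^BF_B$. For every $B\ni o$,
$$\langle a_o,w_oa_o\rangle=\langle h_o,F_B\rangle=\langle E_B(\sigma_oh_o),c^B\rangle+\sum_{S\ni o}\langle\Pi_S^Bh_o,\Pi^B_SF_B\rangle.$$
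Let $B\uparrow T$. The first term tends to zero because $u_o=0$. The family $(\Pi_S^Bh_o)_S$ converges in $\ell^2$, because its entries and its total norm converge. So the sum tends to $\sum_{S\ni o}\langle\Pi_Sh_o,F_S\rangle$, which converges absolutely. By (3.6) and Lemma 3.3, it equals
$$\sum_{S\ni o}\frac1{|S|}\Big\langle\sum_{i\in S}\Pi_Sh_i,\,F_S\Big\rangle=0.$$
Thus $a_o=0$, contradicting (3.3). ∎

## 4. Absence of Metastable States

In this section we fix $\tau_0<1$ and assume that $\tau:=|\theta|\sqrt\Delta\le\tau_0$. Implied constants may depend on $\tau_0$ but not on $\Delta$, and $n\to\infty$ with all other parameters fixed. Let $\varsigma$ be the sign of $\theta$, and put
$$M=\varsigma\,\Delta^{-1/2}\big(A-\tfrac\Delta n\mathbf 1\mathbf 1^{\mathsf T}\big).$$
On typical graphs, $M$ has operator norm at most $2$.

### 4.1 The TAP Equation

For $S\in\mathbb R^V$ define
$$s=S-\bar S,\qquad y=\tanh S-\overline{\tanh S},\qquad b=\overline{\operatorname{sech}^2S},\qquad q=\|y\|^2.$$

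**Proposition 4.1.** *There are $\zeta>0$ and $\Delta_0$ such that the following holds for $\Delta\ge\Delta_0$ and all fixed $\gamma,K'>0$. With high probability, no $S\in[-K',K']^V$ satisfies*
$$\|s\|\ge\gamma\quad\text{and}\quad\|s-\tau My+\tau^2by\|\le\zeta\|s\|.\tag{4.1}$$

*Proof of Theorem 1.1(1) and Theorem 1.2.* For large $\Delta$ we have $\tau\le1-\varepsilon/2$. By Theorem 1.3 and a diagonal argument, it suffices to verify homogeneity with high probability for each fixed $K$ and $\gamma$.

Suppose $\|\psi-\mathrm{BP}_\kappa\psi\|\le\delta$, and put $S_v=\kappa+\sum_{u\sim v}\psi_{u\to v}$. Since $g$ is a contraction, $\psi_{u\to v}=\Gamma(S_u,S_v)$ up to an error of norm $O(\delta)$, where $\Gamma$ solves $\Gamma(x,x')=g(x-\Gamma(x',x))$. Taylor expansion gives
$$\Gamma(x,x')=\theta\tanh x-\theta^2\operatorname{sech}^2x\,\tanh x'+\theta^3\mathcal R(x,x'),$$
where $\mathcal R$ is $O(1)$-Lipschitz. By (G1), $\Delta^{-1}A\operatorname{sech}^2S=b+O(\Delta^{-1/2}\|s\|)$ in norm. Summing over neighbors and centering,
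$$\|s-\tau My+\tau^2by\|=O\big(\Delta^{-1/2}\|s\|+\Delta\delta\big).$$
For large $\Delta$ and small $\delta$, Proposition 4.1 forces $\|s\|<\gamma$. Then $\psi$ is within $O(\gamma+\delta)$ of the constant $\Gamma(\bar S,\bar S)$. ∎

We record some consequences of (4.1) for small $\zeta$. First, $\|s\|\le4\|y\|$. Next, write $\langle s,y\rangle=cq$. Then $c\ge1$, because $x-\tanh x$ and $\tanh x$ are both increasing. Pairing the equation with $y$ gives
$$c+\tau^2b\le2\tau+4\zeta<2.\tag{4.2}$$
In particular, $\tau\ge1/3$. Proposition 4.1 follows from Lemmas 4.2 and 4.5 below.

### 4.2 Solutions of Small Variance

**Lemma 4.2.** *There is $q_0>0$ such that, for small $\zeta$ and large $\Delta$, with high probability (4.1) has no solution with $q\le q_0$.*

*Proof.* We choose, in this order, a small $p$, large $L$ and $C_1$, small $q_0$ and $\zeta$, and a large $\Delta$. Since $q\ge\gamma^2/16$, we may treat one dyadic range of $q$ at a time.

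*Step 1: a sparse source.* Suppose $S$ is a solution. Put $y^0=\tanh S-\tanh\bar S$ and $U=\{v:|s_v|>p\}$, and define
$$x=y^0\mathbf 1_U,\qquad z=(y^0-s\operatorname{sech}^2\bar S)\mathbf 1_U,\qquad a=\tau b.$$
Off $U$ we have $y^0=(b+O(p))s$. Everywhere, $y^0s\ge(y^0)^2$. By (4.2),
$$\|y^0\mathbf 1_{U^c}\|^2\le(b+O(p))\,cq\le(2a-a^2+O(p))\,q.$$
Since $\|y^0\|^2\ge q$, it follows that $\langle x,s\rangle\ge\|x\|^2\ge\frac12(1-\tau_0)^2q$.

Round $x$ and $z$ to multiples of $p^2$. As $|U|\le16qn/p^2$, this changes them by $O(p\sqrt q)$. Then subtract their means, and round $a$ to a multiple of $p$. We keep the names $x,z,a$. Counting lattice points of norm $O(\sqrt q)$, there are at most $\exp(C_p\,nq\log(1/q))$ possible triples.

We have $y=bs+z+O(p\sqrt q)$. Together with (4.1), this gives
$$y=(1-aM+a^2)^{-1}z+O(p\sqrt q),\qquad\langle x,My-ay\rangle\ge c_1q,\tag{4.3}$$
where $c_1>0$ depends only on $\tau_0$.

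*Step 2: recovering $y$ after deletions.* Delete each edge independently with probability $p$. Consider the non-backtracking walks from $u$ that use only retained edges and have length $j\le\ell$. Let $\hat y^\ell_u$ be the sum of $(\varsigma a/\sqrt\Delta)^jz_w$ over these walks, where $w$ is the endpoint. Define $\hat y^\ell_{u\to v}$ in the same way, omitting walks that start with $uv$. Then
$$\hat y_u^\ell=\hat y^\ell_{u\to v}+\frac{\varsigma a}{\sqrt\Delta}\,\mathbf 1_{uv\text{ retained}}\,\hat y^{\ell-1}_{v\to u}.\tag{4.4}$$

Expand $(1-aM+a^2)^{-1}=\sum_ja^jU_j(M)$ in Chebyshev polynomials, so that $\|U_j(M)\|\le j+1$. On $\mathbf 1^\perp$, the matrix counting non-backtracking walks of length $j$, multiplied by $(\varsigma/\sqrt\Delta)^j$, equals $U_j(M)+O_j(1/\Delta)$. Hence $\|\mathbb E\hat y^\ell\|=O(\sqrt q)$ for $\ell\le L$. By (4.3), $\|\mathbb E\hat y^\ell-y\|=O(p\sqrt q)$ for $\ell\in\{L-1,L\}$. By (4.4), the directed versions obey the same bounds.

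Reveal the edges in order of distance from $u$. An edge $w'w$, with $w$ at distance $j$, contributes at most $p(a^2/\Delta)^j(\mathbb E\hat y^{\ell-j}_{w\to w'})^2$ to the variance of $\hat y^\ell_u$. The average variance is therefore $O(pq)$. So, for $\ell\in\{L-1,L\}$, both $\hat y^\ell_u$ and $\hat y^\ell_{u\to v}$ differ from $y_u$ by $O(pq)$ in mean square.

Let $[\,\cdot\,]$ denote truncation to $[-3,3]$. Since $|y|\le2$, truncation preserves this bound, and it is active with average probability $O(pq)$. Let $Y$ be the average of $\varsigma x_v[\hat y^L_u]$ over the deleted directed edges $(u,v)$. By the law of large numbers for local functions, $Y$ is within $o(1)$ of the average of $\varsigma x_v\,\mathbb E[\hat y^L_{u\to v}]$ over all directed edges.

After truncation, (4.4) still holds with its last term multiplied by a factor in $[0,1]$. This factor equals $1$ unless truncation is active. Since $x$ and $y$ are bounded, we obtain
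$$\sqrt\Delta\,Y=\langle x,My-ay\rangle+O(\sqrt p\,q)\ge c_1q/2\tag{4.5}$$
with high probability. Likewise, there are $(p+o(1))\Delta n$ deleted half-edges. Over these half-edges, $x$ has mean $o(1)$, and both $x$ and $[\hat y^L]$ have mean square $O(q)$.

*Step 3: a union bound.* Fix a triple $(x,z,a)$ and condition on the retained edges. This determines $\hat y^L$, and the deleted half-edges are matched uniformly. Assume the moment conditions just stated. Apply (2.1) with
$$\phi(u,v)=\tfrac{\varsigma t}2\big(x_v[\hat y^L_u]+x_u[\hat y^L_v]\big),\qquad t=C_1\Delta^{-1/2}\log(1/q).$$
Under the product law, $\log\mathbb Ee^\phi\le Ct^2q^2e^{Ct}+o(1)$, and $e^{Ct}\le q^{-1/2}$ for large $\Delta$. Thus (4.5) has probability at most
$$\exp\Big(-\frac{pn}2\,C_1q\log\tfrac1q\,\Big(\frac{c_1}2-CC_1\sqrt q\log\tfrac1q\Big)+o(n)\Big).$$
For large $C_1$ and small $q_0$, this remains exponentially small after summing over all triples. ∎

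### 4.3 Solutions of Large Variance

Let $\varphi_\delta$ be the density of $N(0,\delta^2I)$ on $\mathbb R^n$. We need a Gaussian estimate for $M$ and a determinant estimate.

**Lemma 4.3.** *Fix $L,\delta,q_1>0$. Uniformly over $y\in[-2,2]^n$ of variance $q\ge q_1$, $z\in[-L,L]^n$, and $w\in\mathbb R^n$,*
$$\frac1n\log\mathbb E\big[e^{n\langle z,My\rangle}\varphi_\delta(w-My)\big]\le\frac{q\|z\|^2+\langle z,y-\bar y\rangle^2-\log(2\pi q)}2+o_\Delta(1).$$

*Proof.* Round $y$ and $z$ to multiples of $\Delta^{-2}$, and center $y$. This moves $\langle z,My\rangle$ and each coordinate of $My$ by $O_L(\Delta^{-3/2})$. To absorb the change, we replace each one-dimensional Gaussian density by its supremum over a window of that width.

Classify the vertices by $(y_v,z_v)$. Let $P$ be as in (2.1), and put $D=D(P\|\pi\otimes\pi)$. The test function $\phi=\varsigma(z_uy_v+z_vy_u)/\sqrt\Delta$ gives
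$$\langle z,My\rangle-\tfrac\Delta2D\le\tfrac12\big(q\|z\|^2+\langle z,y\rangle^2\big)+o_\Delta(1).$$
The test function $2\phi$ bounds the same expression by $O_L(1)-\Delta D/4$. So the $P$ with $D>\Delta^{-1/2}$ are negligible.

Given $P$, the classes of the partners of the half-edges in each class are uniformly arranged. At the cost of a polynomial factor, we may take them to be independent, with the conditional laws prescribed by $P$. The coordinates $(My)_v$ are then independent. If $D\le\Delta^{-1/2}$, Pinsker's inequality shows that all but an $o_\Delta(1)$ fraction of them have variance $q+o_\Delta(1)$. By the Berry–Esseen theorem, each of these contributes a factor of at most $(2\pi q)^{-1/2}+o_\Delta(1)$. Each remaining coordinate contributes at most $1/\delta$. ∎

**Lemma 4.4.** *Let $D$ be a diagonal matrix with entries in $[0,1]$ and mean $b$, and let $J=I+\tau^2bD-\tau MD$. On typical graphs, for fixed $0<\nu<1$,*
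$$\frac1{2n}\log\det(J^{\mathsf T}J+\nu)=\frac{\tau^2b^2}2+O(\sqrt\nu)+o_\Delta(1).$$

*Proof.* We use the normalized trace and Hilbert–Schmidt norm $\|\cdot\|_2$. Replace $\tau$ by $t\in[0,\tau]$. Let $N_j(u,v)$ be the sum of $\prod_{i=1}^j(\varsigma D_{u_i}/\sqrt\Delta)$ over non-backtracking walks $u=u_0,\dots,u_j=v$.

Rows of $N_j$ at tree-like vertices have Euclidean length at most $1$. By (G1), the neighborhood averages of $D$ are $b+O(\Delta^{-1/2})$ in norm. Hence
$$MDN_j=N_{j+1}+bDN_{j-1}+O(\Delta^{-1/2})$$
in $\|\cdot\|_2$, where $N_{-1}=0$. So $R=\sum_{j\le\ell}t^jN_j$ satisfies $\|R\|_2=O(1)$ and $JR=I+E$, with $\|E\|_2=O(\tau_0^\ell+\Delta^{-1/2})$. Take $\ell=\Delta$.

Substituting $I=JR-E$ gives
$$(J^{\mathsf T}J+\nu)^{-1}J^{\mathsf T}=R-\nu(J^{\mathsf T}J+\nu)^{-1}R+o_\Delta(1)$$
and
$$\|\nu(J^{\mathsf T}J+\nu)^{-1}\|_2=\|\nu(JJ^{\mathsf T}+\nu)^{-1}(JR-E)\|_2=O(\sqrt\nu)+o_\Delta(1).$$
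Up to these errors, the $t$-derivative of the left side of the lemma is $\operatorname{tr}[R(2tbD-MD)]=tb^2+o_\Delta(1)$. Integrate from $0$ to $\tau$. ∎

**Lemma 4.5.** *Fix $q_0>0$. For small $\zeta$ and large $\Delta$, with high probability (4.1) has no solution with $q\ge q_0$.*

*Proof.* We choose, in this order, a large $L$, small $\iota$, $\nu$, $\delta$ and $\zeta$, and a large $\Delta$. We write $o_*(1)$ for errors that these choices make arbitrarily small.

Put $\eta=\overline{\tanh S}$. Since $\|s\|\le4$ and $q\ge q_0$, the parameters $(\bar S,\eta,b,q,c)$ of a solution lie in a compact set that does not depend on $\Delta$. Fix a point of a $\zeta$-net of the admissible parameters. For $x\in\mathbb R^n$ put
$$y(x)=\tanh(\bar S+x)-\eta,\qquad\mathcal T(x)=x-\tau My(x)+\tau^2b\,y(x).$$
Let $\mathcal D$ be the set of $x$ with $\|x\|\le5$ for which $\bar y$, $\|y\|^2$, $\langle x,y\rangle$ and $\overline{\operatorname{sech}^2(\bar S+x)}$ are within $\iota$ of $0$, $q$, $cq$ and $b$. Define
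$$\mathcal I=\int_{\mathcal D}\varphi_\delta(\mathcal T(x))\,dx.$$

*A solution makes $\mathcal I$ large.* Let $s$ come from a solution with parameters near the net point, and let $J$ be the Jacobian of $\mathcal T$ at $s$. Take $\xi\sim N(0,\delta^2(J^{\mathsf T}J+\nu)^{-1})$. With high probability $s+\xi\in\mathcal D$. By Taylor's theorem,
$$\big(\mathbb E\|\mathcal T(s+\xi)\|^2\big)^{1/2}\le\delta+O(\zeta+\delta^2/\nu).$$
So $\|\mathcal T(s+\xi)\|^2\le(1+o_*(1))\delta^2$ with probability bounded below in $n$. Restrict the integral to this event and compare $\varphi_\delta(\mathcal T)$ with the density of $\xi$. Lemma 4.4 gives
$$\frac1n\log\mathcal I\ge-\frac1{2n}\log\det(J^{\mathsf T}J+\nu)-o_*(1)=-\frac{\tau^2b^2}2-o_*(1).\tag{4.6}$$

*The first moment.* Put $t=(c-\tau^2b)/2$ and $\lambda_0=(t+\tau^2b)/\tau$. By (4.2) and $c\ge1$,
$$(1-\tau_0^2)/2\le t\le\min(1-\tau^2b,\ \tau_0+2\zeta).\tag{4.7}$$
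For $x\in\mathcal D$ let $w=(x+\tau^2by)/\tau$, so that $\mathcal T(x)=\tau(w-My)$. Also let
$$v=(x-ty)/\tau=w-\lambda_0y.$$
Let $z$ be $v/q$ truncated to $[-L,L]$. Then $\langle z,y\rangle=(c-t)/\tau+o_*(1)=\lambda_0+o_*(1)$. Completing the square, with $\delta'=\delta/\tau$,
$$\varphi_\delta(\mathcal T(x))=\tau^{-n}e^{n\langle z,My-w\rangle+n\delta'^2\|z\|^2/2}\,\varphi_{\delta'}(w-\delta'^2z-My).$$
Define $\Lambda(r)=\max_{|r'|\le L}(rr'-qr'^2/2)$. Lemma 4.3 now gives
$$\mathbb E\,\varphi_\delta(\mathcal T(x))\le e^{-n\lambda_0^2/2+o_*(1)n}\prod_i\frac{e^{-\Lambda(v_i)}}{\sqrt{2\pi\tau^2q}}.$$

Change variables from $x_i$ to $v_i$. By concavity of the logarithm,
$$\tau\,\frac{dv_i}{dx_i}=1-t\operatorname{sech}^2(\bar S+x_i)\ge(1-t)^{\operatorname{sech}^2(\bar S+x_i)}.$$
Also $\int e^{-\Lambda}\to\sqrt{2\pi q}$ as $L\to\infty$. Therefore
$$\frac1n\log\mathbb E\,\mathcal I\le-\frac{\lambda_0^2}2-b\log(1-t)+o_*(1)=-\frac{\tau^2b^2}2-\frac{t^2}{2\tau^2}+b\sum_{j\ge2}\frac{t^j}j+o_*(1).$$
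By (4.7), $\tau^2b\le1-t$. Moreover,
$$-\frac{t^2}2+(1-t)\sum_{j\ge2}\frac{t^j}j=-\sum_{j\ge3}\frac{t^j}{j(j-1)}\le-\frac{t^3}6.$$
Hence $\frac1n\log\mathbb E\,\mathcal I\le-\tau^2b^2/2-t^3/6+o_*(1)$. Since $t$ is bounded below, Markov's inequality shows that (4.6) is exponentially unlikely. A union bound over the net completes the proof. ∎

## 5. Slow Relaxation from the Reconstruction Threshold On

*Proof of Theorem 1.1(2).* Suppose $\mathrm{gap}(\mathcal K_{\beta,n/2})\ge c/n$ along a typical sequence. Choose vertices whose neighborhoods are trees of growing radius, and let $\nu$ be a subsequential limit on $T$ of the law of the spins around them. The measure $\nu$ is invariant under the global spin flip. The gap bound gives
$$\operatorname{Var}_\nu\phi\le C\sum_v\|\nabla_v\phi\|^2\tag{5.1}$$
for every local function $\phi$.

Put $\Lambda=\frac2n\sum_{u\in\sigma}e^{\beta(m_G(\sigma-u)-m_G(\sigma))}$. One exchange changes $\Lambda$ by $O(1/n)$, so the gap bound gives $\operatorname{Var}\Lambda=O(1/n)$. Exchanging the spin at $v$ with a uniform opposite spin shows that
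$$\mathbb E[\mathbf 1_{v\in\sigma}\phi(\sigma)]=\mathbb E\big[\mathbf 1_{v\notin\sigma}\,\Lambda\,e^{\beta(m_G(\sigma+v)-m_G(\sigma))}\phi(\sigma+v)\big]+O(1/n).$$
So $\nu$ is a Gibbs measure with a constant field. By symmetry, this field is zero.

Local functions form a core for the Glauber generator on $T$ [16]. Thus (5.1) makes the dynamics ergodic in $L^2(\nu)$, and $\nu$ is extremal. An extremal Gibbs measure on a tree is a Markov chain [11, Theorem 12.6]. By symmetry, $\nu$ must be the chain with correlations $\theta^{d(u,v)}$.

For $\phi=\sum_{d(o,v)=R}\sigma_v$, the ratio $\operatorname{Var}_\nu\phi\big/\sum_v\|\nabla_v\phi\|^2$ is at least a constant times $\sum_{j\le R}\rho^{2j}$. This is unbounded when $\rho\ge1$, contradicting (5.1). ∎
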